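\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, a4wide, hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pt}{[\mathrm{pt}]}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\step}[1]{\par\vspace{0.3cm}\noindent\textit{#1}}

\begin{document}

\title{A remark on autonomous flows and Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed surface of genus at least two is known to have Hamiltonian diffeomorphisms arbitrarily far, in Hofer's metric, from the autonomous ones. We show that autonomous maps can be replaced here by products of any fixed number of them. To do so we construct a non-zero Hofer-Lipschitz homogeneous quasimorphism which vanishes on autonomous maps, starting from a rank one summand in the quantum homology of a symmetric product.
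\end{abstract}

\maketitle

Surfaces will be closed, connected and equipped with an area form, and homology has rational coefficients unless otherwise stated. On a symplectic manifold $(M,\Omega)$, the vector field of a closed $1$-form $\beta$ is defined by $\iota_{X_\beta}\Omega=\beta$. A Hamiltonian $H$ is a smooth function on $[0,1]\times M$, and $\phi_H^t$ is its flow. A real function $\nu$ on a group is a \textit{homogeneous quasimorphism} with defect at most $D$ if $\nu(\phi^k)=k\nu(\phi)$ for all $k\in\Z$ and $|\nu(\phi\psi)-\nu(\phi)-\nu(\psi)|\leq D$.

Let $\Sigma_0$ be a surface of genus at least two. The Hofer distance $d_H(\phi,\psi)$ on $\Ham(\Sigma_0)$ is the infimum of $\int_0^1\mathrm{osc}(H_t-H'_t)\,dt$ over Hamiltonians $H,H'$ with time-one maps $\phi,\psi$. A map is \textit{autonomous} if it is generated by a time-independent Hamiltonian, and we write $\Aut^m$ for the set of products of $m$ such maps. These sets exhaust the group. Polterovich and Shelukhin \cite{PS} proved that
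\begin{equation}\label{far}
\sup_{\phi\in\Ham(\Sigma_0)} d_H(\phi,\Aut^m)=\infty
\end{equation}
when $m=1$ and the genus is at least four, and Chor \cite{Cho} treated genus two and three. On the other hand, Brandenbursky \cite{Bra} showed that $\Aut^m\neq\Ham(\Sigma_0)$ for every $m$, using quasimorphisms obtained by averaging over trajectories as in \cite{GG}; see also \cite{BM}.

This leaves the question of whether (\ref{far}) holds for all $m$, which to our knowledge was open for these surfaces already when $m=2$. The eggbeater maps of \cite{PS} and \cite{Cho} belong to $\Aut^2$, and Khanevsky \cite{Kha} showed that large families of averaged quasimorphisms are discontinuous for $d_H$. (For recent progress on the Hofer geometry of the sphere by means of quasimorphisms on braids, see \cite{PS3}.) We answer the question affirmatively.

\begin{thm}
Let $\Sigma_0$ have genus at least two. There is a non-zero homogeneous quasimorphism $\nu:\Ham(\Sigma_0)\to\R$ which is Lipschitz for Hofer's metric, and which vanishes on all autonomous maps and on all maps supported in a disc.
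\end{thm}

\begin{cor}
There are $\phi\in\Ham(\Sigma_0)$ and $a,b>0$ such that
\begin{equation*}
d_H(\phi^k,\Aut^m)\geq ak-bm\qquad\text{for all }k,m\geq1.
\end{equation*}
In particular (\ref{far}) holds for every $m$. This remains true if each of the $m$ factors is also allowed to be a commutator in $\Ham(\Sigma_0)$ or a map supported in a disc.
\end{cor}
\begin{proof}[Proof of Corollary]
Let $\nu$ have defect $D_\nu$ and Lipschitz constant $L_\nu$. Its absolute value is at most $D_\nu$ on each allowed factor, hence at most $2mD_\nu$ on a product $\psi$ of $m$ of them. Choosing $\phi$ with $\nu(\phi)>0$, we get $L_\nu\, d_H(\phi^k,\psi)\geq k\nu(\phi)-2mD_\nu$.
\end{proof}

The construction starts from an argument of Lin \cite{Lin}. He showed that a taut foliation on a rational homology sphere forces a one-dimensional direct summand in reduced Floer homology, because its two contact classes are killed by $U$ and pair non-trivially. The quantum homology of $\Sym^{2g-2}\Sigma$ is expected to be a version of the monopole Floer homology of $S^1\times\Sigma$ (see \cite{BT}, \cite{Per2}), in the spin$^c$ structure of the foliation by surfaces, up to conjugation. We will not use this correspondence, but will run Lin's argument directly in quantum homology. There the summand is a field, and Entov and Polterovich \cite{EP}, \cite{EP2} showed that a field summand gives a quasimorphism.

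\begin{remark}
Several other ideas are borrowed. Studying surface maps through symmetric products, with a parameter weighting the diagonal, comes from \cite{MS}, \cite{PS2} and \cite{CGHMSS}, and K\"ahler forms which are standard away from the diagonal appear in \cite{Per}. The quantum cohomology of symmetric products was studied in \cite{BT}. The formula we find for autonomous maps is the one satisfied by Py's quasimorphism \cite{Py}, and Step 3 adapts the treatment of commutators in \cite{KK}, \cite{KKMM}.
\end{remark}

\begin{proof}[Proof of Theorem]
Until the last step we work with a surface $(\Sigma,\omega)$ of area one and genus $g\geq3$, which will be a finite cover of $\Sigma_0$. We construct a family of quasimorphisms $\zeta_\lambda$, and $\nu$ will be the difference of two of them. Set $N=g-1$ and $n=2N$.

\step{Step 1: the summand.}
Fix a complex structure on $\Sigma$ and let $X=\Sym^n\Sigma$. We recall some classical facts from \cite{Mac}, \cite{ACGH}. The fibre of the Abel--Jacobi map $X\to\mathrm{Pic}^n(\Sigma)$ over the canonical bundle is $P\cong\mathbb{CP}^N$, and away from it the map is a bundle with fibre $P'\cong\mathbb{CP}^{N-1}$. The class $\eta\in H^2(X)$ dual to $z+\Sym^{n-1}\Sigma$ is ample and restricts to the hyperplane class on the fibres. The ring $H^*(X)$ is generated by $\eta$ and $H^1(X)$, the latter being pulled back from $\mathrm{Pic}^n(\Sigma)$. Modulo the ideal generated by $H^1(X)$, the total Chern class of $X$ is $(1+\eta)^N$.

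It follows that the normal bundle of $P$ has total Chern class $(1+\eta)^{-1}$, so that
\begin{equation}\label{self}
[P]\cdot[P]=(-1)^N.
\end{equation}
It also follows that $\eta\cap[P]=[P']$, and that every sphere is homologous to an integer multiple of a line $\ell\subset P$, for which $c_1(\ell)=N$. Hence any K\"ahler form $\Omega$ on $X$ is spherically monotone. Put $A=\Omega(\ell)$. The quantum homology is $QH=H_*(X)\otimes\Q[T^{\pm1}]$, where $T$ has degree $n$, the unit $[X]$ has degree $2n$, and curves in the class $j\ell$ are counted with weight $T^{-j}$. Let $U$ be quantum multiplication by $\eta$. We claim that
\begin{equation*}
\bc=[P]-T\pt
\end{equation*}
is killed by $U$ and by $H^1(X)$.

Every connected union of rational curves lies in a fibre of the Abel--Jacobi map. Therefore a genus zero Gromov--Witten invariant vanishes if one constraint lies in a fibre and another is disjoint from that fibre. We take the point constraint in $P'$. Classes in $H^1(X)$ are dual to cycles disjoint from $P\cup P'$, so they kill $[P]$ and $\pt$. The terms with $j\geq1$ in $U[P]$, and with $j\geq2$ in $U\pt$, are detected by cycles of dimension at most two. As $N\geq2$, these can be made disjoint from $P\cup P'$, so those terms vanish. Finally, the lines through the point lie in $P'$. They are regular because $P'$ has trivial normal bundle, and exactly one passes through each other point of $P'$. Thus $U[P]=[P']$ and $U\pt=T^{-1}[P']$, proving the claim.

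By induction on the degree, $\eta$ and $H^1(X)$ generate $QH$ as a $\Q[T^{\pm1}]$-algebra. So $\bc$ spans an ideal, and $\bc*\bc=\kappa\bc$ for some $\kappa\in\Q[T^{\pm1}]$. The coefficient of $\pt$ in $\bc*\bc$ is the pairing of $\bc$ with itself, which is $(-1)^N$ by (\ref{self}). Hence $\kappa=(-1)^{N+1}T^{-1}$, and
\begin{equation*}
e=(-1)^{N+1}\big(T[P]-T^2\pt\big)
\end{equation*}
is an idempotent with $e*QH=\Q[T^{\pm1}]\,e$. This is the required direct summand.

\step{Step 2: spectral invariants.}
For a closed symplectic manifold $M$, let $\G(M)$ be the set of Hamiltonians, where two are identified if their flows are homotopic with fixed endpoints and they have the same mean over $[0,1]\times M$. Concatenation in time makes it a group, isomorphic to $\widetilde{\Ham}(M)\times\R$. A smooth path in $\G(M)$ has a generating Hamiltonian, whose additive constant is fixed by the $\R$ factor.

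A non-zero homogeneous class $a\in QH$ has a spectral invariant $c(a;\cdot):\G(X)\to\R$. It is natural under symplectomorphisms and has the following properties \cite{Oh}, \cite{EP}, \cite{EP3}.
\begin{enumerate}
\item[(a)] $c(a;K)-c(a;K')\leq\int_0^1\max(K_t-K'_t)\,dt$.
\item[(b)] $c(a*b;\Phi\Psi)\leq c(a;\Phi)+c(b;\Psi)$.
\item[(c)] $c(qT^ja;\Phi)=c(a;\Phi)+jA$ for $q\in\Q^*$, and $c(a;0)$ is $A$ times the highest power of $T$ in $a$.
\item[(d)] $c(a;\Phi)=-\inf c(b;\Phi^{-1})$, over those $b$ for which $T^0\pt$ has non-zero coefficient in $a*b$.
\item[(e)] If $\Phi$ is non-degenerate, $c(a;\Phi)$ is the action of a capped one-periodic orbit whose degree is that of $a$.
\end{enumerate}
In (e) the degree is $n$ plus the Conley--Zehnder index, normalized to be the Morse index at the critical points of a small Morse function. The change of capping corresponding to $T$ adds $n$ to the degree and $A$ to the action.

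Write $c(\Phi)=c(e;\Phi)$, so that $c(0)=2A$. If $b$ is as in (d) for $a=e$, then $e*b$ is a non-zero rational multiple of $T^{-2}e$, and (b), (c) give $c(b;\Phi^{-1})\geq c(\Phi^{-1})-4A$. Therefore $c(\Phi)+c(\Phi^{-1})\leq4A$, and so
\begin{equation*}
c(\Phi)+c(\Psi)-4A\leq c(\Phi\Psi)\leq c(\Phi)+c(\Psi).
\end{equation*}
As in \cite{EP}, it follows that $\zeta(\Phi)=\lim c(\Phi^k)/k$ is a homogeneous quasimorphism on $\G(X)$ with defect at most $D=8A$. It satisfies the inequality in (a), it is invariant under $\Symp_0(X)$, and
\begin{equation}\label{close}
c-4A\leq\zeta\leq c.
\end{equation}

Call a closed set $Z\subset X$ \textit{superheavy} if $\zeta(K)=0$ for every Hamiltonian $K$ vanishing on $[0,1]\times Z$. Mak, Sun and Varolgunes proved that every smooth function on $X$ has a level set $Z$ such that $\zeta(F)\geq\min_ZF$ for all $F\in C^\infty(X)$ \cite[Corollary 1.9 and Remark 1.2]{MSV}. Applying this to $-F$ gives $\zeta(F)\leq\max_ZF$, and (a) then shows that $Z$ is superheavy.

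\step{Step 3: commutators.}
Let $\beta,\gamma$ be closed $1$-forms with flows $f^s,h^s$, and write $f=f^1$, $h=h^1$. Consider the Hamiltonian
\begin{equation*}
C(\beta,\gamma)_t=\int_0^1\beta(X_\gamma)\circ h^s\circ f^t\,ds.
\end{equation*}
Its differential is $(f^t)^*(h^*\beta-\beta)$, so it generates the path $f^{-t}h^{-1}f^th$, which represents $[f,h]=f^{-1}h^{-1}fh$ in $\widetilde{\Symp}_0$. Its mean is the mean of $\beta(X_\gamma)$, a bilinear function of the two cohomology classes. We claim that on $X$
\begin{equation}\label{comm}
|\zeta(C(\beta,\gamma))|\leq D\quad\text{if $\beta$ is a real multiple of a form with integer periods.}
\end{equation}

Write $z(\beta,\gamma)=\zeta(C(\beta,\gamma))$. Each of $[f^k,h]$ and $[f,h^k]$ is a product of $k$ conjugates of $[f,h]$. Hence $z(k\beta,\gamma)$ and $z(\beta,k\gamma)$ are within $kD$ of $kz(\beta,\gamma)$. Replacing $\beta$ by a cohomologous form replaces $f$ by $fu$ with $u\in\widetilde{\Ham}(X)$. Since $[fu,h]=u^{-1}[f,h]u\cdot u^{-1}\cdot h^{-1}uh$, this changes $z$ by at most $2D$.

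Now let $\beta$ be a multiple of $d\vartheta$, with $\vartheta:X\to\R/\Z$. Some level set of $\cos2\pi\vartheta$ is superheavy, and it misses $\vartheta^{-1}(I)$ for some open arc $I$. Choose $\beta'=\sigma(\vartheta)d\vartheta$ cohomologous to $\beta$, with $\sigma$ compactly supported in $I$. The flow of $\beta'$ preserves $\vartheta$. So for a large fixed integer $m$, and all $k$, the Hamiltonian $C(k\beta',\gamma/m)$ is supported in $\vartheta^{-1}(I)$, and $z(k\beta',\gamma/m)=0$. We obtain in turn
\begin{equation*}
|z(k\beta,\gamma/m)|\leq2D,\qquad|z(k\beta,\gamma)|\leq3mD,\qquad|z(\beta,\gamma)|\leq D+3mD/k.
\end{equation*}
Letting $k\to\infty$ proves (\ref{comm}).

\step{Step 4: compactifying the configuration space.}
Let $\Delta\subset X$ be the hypersurface of non-reduced divisors. Its complement is the unordered configuration space $\Conf$, with the symplectic form $\omega_\Conf$ induced from $(\Sigma,\omega)^n$. Neither $\Conf$ nor $\omega_\Conf$ depends on the complex structure. Fix $0<\lambda<1/n^2$.

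The class $\eta+\lambda[\Delta]$ is K\"ahler for every complex structure. Indeed, on $\Sigma\times\Sigma$ the diagonal plus $N$ times the sum of the two fibres is nef, as it has intersection zero with the diagonal. Summing over pairs of factors of $\Sigma^n$ shows that $[\Delta]+n(n-1)\eta$ is nef, and $\eta$ is ample. By the Riemann--Hurwitz formula $\Delta\cdot\ell=3n$, so in this class
\begin{equation}\label{area}
A=1+3n\lambda.
\end{equation}

A \textit{model} of a compact set $L\subset\Conf$ is a positively oriented complex structure on $\Sigma$, together with a K\"ahler form on $X$ in the class $\eta+\lambda[\Delta]$ which equals $\omega_\Conf$ near $L$. Models exist for every $L$ and every complex structure. To see this, note that $\omega_\Conf$ extends to a closed current in the class $\eta$ with continuous local potentials, namely sums of local potentials of $\omega$. Adding $\lambda$ times the current of integration on $\Delta$ gives a current $\Omega'+i\partial\bar\partial\varphi$, where $\Omega'$ is K\"ahler and $\varphi$ is smooth on $\Conf$ and tends to $-\infty$ along $\Delta$. Take a smooth convex function $\tau$ which is constant near $-\infty$ and is the identity on $[\min_L\varphi-1,\infty)$. Then
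\begin{equation*}
\Omega'+i\partial\bar\partial\tau(\varphi)=(1-\tau'(\varphi))\,\Omega'+\tau'(\varphi)\,\omega_\Conf+\tau''(\varphi)\,i\partial\varphi\wedge\bar\partial\varphi
\end{equation*}
is a model.

Models are also unique in the following sense: \textit{for every compact $L$ there is a compact $L'\supset L$ such that any two models of $L'$ are related by a symplectomorphism which is the identity on $L$ and preserves $e$}. Take for $L'$ a compact domain, containing $L$ in its interior, whose inclusion in $\Conf$ is a homotopy equivalence. Join the two complex structures by a path. The corresponding symmetric products form a smooth bundle over $[0,1]$, which we trivialize by the identity near $L'$. The classes $\eta$, $[\Delta]$ and $[P]$ are then constant. Taming is an open and convex condition, so by patching models with a partition of unity on $[0,1]$ we join the two given forms by cohomologous symplectic forms $\Omega_s$, all equal to $\omega_\Conf$ on $L'$.

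Write $\partial_s\Omega_s=d\sigma_s$, so that $\sigma_s$ is closed on $L'$. The restriction $H^1(X;\R)\to H^1(\Conf;\R)$ is onto, because $\Delta$ is irreducible and homologically non-trivial. After subtracting closed forms we may thus assume that $\sigma_s$ vanishes on $L$, and Moser's argument gives the symplectomorphism.

\step{Step 5: superheavy products of pants.}
A \textit{pants system} on a surface is a collection of disjoint compact pairs of pants, all of whose boundary curves are non-separating, and whose complement is a union of annuli. On $\Sigma$ it has $n$ members $Y_1,\dots,Y_n$ and defines a compact set $Q=Y_1\times\dots\times Y_n\subset\Conf$. We claim that \textit{$Q$ is superheavy in every model of a sufficiently large compact set}.

Say that a $1$-form $\alpha$, holomorphic for some complex structure, is \textit{adapted} to the system if:
\begin{itemize}
\item $\mathrm{Re}\,\alpha$ has integer periods;
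\item $\alpha$ has exactly one zero in each $Y_i$ (so all its zeros are simple);
\item there is a smooth $\rho:\Sigma\to[0,1]$, supported in the interior of $\bigcup Y_i$ and equal to $1$ near the zeros, with $d\rho\wedge\mathrm{Re}\,\alpha=0$.
\end{itemize}
To construct one, choose a real cohomology class which is non-zero on the core of each annulus, and orient each core so that the value $w$ is positive. Assign to that annulus the cylinder $[0,1]\times\R/w\Z$ with the form $dx+i\,dy$. At each $Y_i$ two cylinders arrive from one side and one from the other, and the circumference of the last is the sum of the other two. Join the two short boundary circles in a figure eight and glue the long one to it by translations. The result is a Riemann surface with a holomorphic form having a simple zero at each vertex. Identify it with $\Sigma$, preserving orientations, so that the components of $\{x\leq1/4\}\cup\{x\geq3/4\}$ become the $Y_i$, and take $\rho$ to be a function of $x$.

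Now use this complex structure, and any model of $Q$. The form $\alpha$ induces a holomorphic $1$-form $\beta+i\gamma$ on $X$ with the same periods, equal on $\Conf$ to the sum of the copies of $\alpha$. It vanishes at a divisor exactly when $\alpha$ vanishes on that divisor \cite{ACGH}. Since $n=2g-2$, its only zero is therefore $o=\mathrm{div}(\alpha)\in Q$. As the metric is K\"ahler,
\begin{equation}\label{kahler}
\beta(X_\gamma)=-\gamma(X_\beta)=|\beta|^2=|X_\beta|^2=|X_\gamma|^2.
\end{equation}
Define a smooth function $F:X\to[0,1]$ by
\begin{equation*}
F=1-\rho(z_1)\cdots\rho(z_n)\ \text{ on }Q,\qquad F=1\ \text{ elsewhere.}
\end{equation*}
It vanishes near $o$ and is invariant under the flow $f^s$ of $\beta$. By (\ref{kahler}), the function $\int_0^1\beta(X_\gamma)\circ h^s\,ds$ is positive away from $o$, so it is at least $\varepsilon F$ for some $\varepsilon>0$. Hence $C(k\beta,\gamma)\geq k\varepsilon F$ for all $k\geq1$, and (\ref{comm}) forces
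\begin{equation}\label{null}
\zeta(F)=0.
\end{equation}
Since $F$ is constant outside $Q$, Step 4 shows that (\ref{null}) holds in all models of a large compact set, whatever their complex structure. A Hamiltonian vanishing on $Q$ lies between two multiples of $F$, and the claim follows.

\step{Step 6: quasimorphisms on the surface.}
For a Hamiltonian $H$ on $\Sigma$, let $H^\oplus=\sum_iH(z_i)$ be the induced one on $\Conf$. An \textit{$L$-extension} of $H$ is a Hamiltonian $\hat H$, on a model of $L$, which equals $H^\oplus$ on $L$. We will show that
\begin{equation}\label{limit}
\zeta_\lambda(H)=\lim_L\zeta(\hat H)
\end{equation}
exists as $L$ exhausts $\Conf$, uniformly over all models and $L$-extensions, and depends only on the class of $H$ in $\G(\Sigma)$.

Let $H^0,H^1$ represent the same class, and join them by a smooth family $H^s$ of representatives. Fix a pants system (one is constructed in Step 8). Take $L$ so large that $Q$ is superheavy in all its models, and that the interior of $L$ contains all time-one trajectories of the $(H^s)^\oplus$ which start in $Q$. Two $L$-extensions $\hat H^0,\hat H^1$ on the same model can be joined by a family $\hat H^s$ equal to $(H^s)^\oplus$ near these trajectories. The path $s\mapsto[\hat H^s]^{-1}[\hat H^0]$ in $\G(X)$ is generated by
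\begin{equation*}
-\int_0^1\partial_s\hat H^s_t\circ\phi^t_{\hat H^s}\,dt.
\end{equation*}
This vanishes on $Q$, because the same formula on $\Sigma$ generates a constant path. So $\zeta([\hat H^1]^{-1}[\hat H^0])=0$, and $|\zeta(\hat H^0)-\zeta(\hat H^1)|\leq D$. Applying this to $k$-fold concatenations, we find a compact set $L_k$ for which the bound improves to $D/k$.

Take first $H^0=H^1=H$, and fix a compactly supported $\chi:\Conf\to[0,1]$ equal to $1$ on $L_k$. For large $L$, Step 4 shows that $\zeta(\chi H^\oplus)$ has the same value in all models of $L$, and every $\zeta(\hat H)$ is within $D/k$ of that value. So the limit (\ref{limit}) exists. The general case then shows that it is defined on $\G(\Sigma)$.

Concatenations of extensions are extensions, so $\zeta_\lambda$ is a homogeneous quasimorphism. Using the extensions $\chi H^\oplus$ and (a), we also get
\begin{equation}\label{lip}
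|\zeta_\lambda(H)-\zeta_\lambda(H')|\leq n\int_0^1\max|H_t-H'_t|\,dt,\qquad\zeta_\lambda(H+a)=\zeta_\lambda(H)+na\quad(a\in\R).
\end{equation}
Finally, Step 5 gives
\begin{equation}\label{py}
\zeta_\lambda(H)=a_1+\dots+a_n\quad\text{if $H\equiv a_i$ on $Y_i$ for some pants system.}
\end{equation}

\step{Step 7: dependence on $\lambda$.}
Let $\alpha$ be adapted to a pants system, and assume that near each zero there is a holomorphic coordinate $z=x+iy$ in which $\alpha=z\,dz$ and $\omega=dx\wedge dy$. We claim that
\begin{equation}\label{value}
\lim_{r\to\infty}\zeta_\lambda\big(C(r\,\mathrm{Re}\,\alpha,r\,\mathrm{Im}\,\alpha)\big)=A.
\end{equation}
Work in a model of $Q$ with the complex structure of $\alpha$, and keep the notation $\beta,\gamma,o,F$ of Step 5. Fix $k\geq1$ and put
\begin{equation*}
\Phi_r=[C(r\beta,r\gamma)],\qquad\Psi_r=[rF]\,\Phi_r^k\in\G(X).
\end{equation*}
We will show that
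\begin{equation}\label{exact}
c(\Psi_r)=(k+1)A\quad\text{for all }r\geq r_k,
\end{equation}
where $r_k$ \textit{does not depend on the model}. The factor $[rF]$ is there to ensure this uniformity.

Given $x_0\in X$, apply $h^r,f^r,h^{-r},f^{-r}$ in this order, $k$ times over. This traces a broken path with $4k$ legs, the $j$th of which ends at a point $x_j$. Let $E_j=\int|\beta|^2dt$ be the energy of the $j$th leg. On the universal cover write $\beta=dp$ and $\gamma=dq$. By the composition formula and (\ref{kahler}), the path $r\mapsto\Phi_r$ is generated by the function whose value at $x_4$ is
\begin{equation*}
q(x_1)+p(x_2)-q(x_3)-p(x_4)=E_2+E_3.
\end{equation*}
The additive constant is correct: if $v$ is the mean of $|\beta|^2$, this function has mean $2rv$, while $C(r\beta,r\gamma)$ has mean $r^2v$. Consequently $r\mapsto\Psi_r$ is generated by the function $G_r$ given by
\begin{equation*}
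G_r(\Psi_r(x_0))=F(x_{4k})+\sum_{i=1}^k(E_{4i-2}+E_{4i-1})\geq0.
\end{equation*}
So $c(\Psi_r)$ is non-decreasing in $r$. By (\ref{close}), (\ref{comm}) and (\ref{null}),
\begin{equation}\label{bounded}
0\leq c(\Psi_r)\leq(k+2)D.
\end{equation}

Next we examine the fixed point $o$. Choose polydiscs $B'\Subset B$ centred at $o$, with $B$ inside the given coordinate charts and $F=0$ on $B$. On each factor of $B$ the two flows are linear, with Hamiltonians $(x^2-y^2)/2$ and $xy$. Their commutator $M_r\in SL_2(\R)$ has trace $2-4\sinh^4r$, so it does not have eigenvalue $1$ for any $r>0$. For small $r$ it is generated by a small positive definite quadratic Hamiltonian. Its Conley--Zehnder index is therefore $-1$ for all $r>0$. For $r\geq1$ it is hyperbolic, so $M_r^k$ is non-degenerate of index $-k$.

Thus, for $r\geq1$, the point $o$ is a non-degenerate fixed point of $\Psi_r$, whose constant capping has action $0$ and degree $n-kn$. Its capping of degree $2n$ has action $(k+1)A$.

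We now show that there is $\delta>0$, independent of the model, such that for $r\geq1$
\begin{equation}\label{gap}
G_r\geq\delta\ \text{ at every contractible fixed point of $\Psi_r$ other than $o$.}
\end{equation}
The closure $Q'$ of $\{F<1\}$ is a compact subset of the interior of $Q$, where the metric does not depend on the model. The energy of a leg is also the integral of $|\beta|$ with respect to arc length, and $\beta$ vanishes only at $o$. We can therefore choose $\delta\in(0,1)$, using only the geometry of $Q$, such that:
\begin{itemize}
\item a leg of duration at least $1$ and energy less than $\delta$ which ends in $Q'$ ends in $B'$;
\item a broken path of total energy less than $2\delta$ which meets $B'$ stays in $B$.
\end{itemize}
Suppose that $x_0$ is a contractible fixed point with $G_r(x_0)<\delta$. Since $F$ is invariant under $f^s$, we have $F(x_{4k-1})=F(x_{4k})<1$. Also $E_{4k-1}<\delta$, so $x_{4k-1}\in B'$. Hence $F$ vanishes near $x_{4k-1}$, and by invariance near $x_{4k}$. So $x_{4k}$ is stationary for the flow of $F$, and the broken path is itself a contractible loop. The integrals of $\beta$ and $\gamma$ over it vanish, which by (\ref{kahler}) means
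\begin{equation*}
\sum_iE_{4i-3}=\sum_iE_{4i-1},\qquad\sum_iE_{4i}=\sum_iE_{4i-2}.
\end{equation*}
The total energy is then less than $2\delta$, so the loop stays in $B$. As $M_r^k$ has no non-zero fixed vector, $x_0=o$. This proves (\ref{gap}).

Suppose that $c(\Psi_r)\neq(k+1)A$ for all $r$ in an interval $[r',r'']\subset[1,\infty)$. We claim that
\begin{equation}\label{slope}
c(\Psi_{r''})-c(\Psi_{r'})\geq\delta(r''-r').
\end{equation}
By the theorems of Sard and Fubini, there are $\psi_j\in\G(X)$, generated by Hamiltonians tending to zero in $C^\infty$, such that $\psi_j\Psi_r$ is non-degenerate for almost every $r$. Near such an $r$, the capped orbits of degree $2n$ form finitely many smooth branches. Along each, the derivative of the action is the value of $G_r\circ\psi_j^{-1}$ at the fixed point. By (e), the Lipschitz function $r\mapsto c(\psi_j\Psi_r)$ therefore has derivative $G_r(\psi_j^{-1}x)$ almost everywhere, for some fixed point $x$ having a capping of degree $2n$ and action $c(\psi_j\Psi_r)$.

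As $j\to\infty$, such pairs $(r,x)$ accumulate only at contractible fixed points of the maps $\Psi_r$. They cannot accumulate at $o$: by its non-degeneracy the degree and the action would pass to the limit, giving $c(\Psi_r)=(k+1)A$. So by (\ref{gap}) and compactness, the derivative is almost everywhere at least $\delta-\varepsilon_j$, where $\varepsilon_j\to0$. Integrating and passing to the limit gives (\ref{slope}).

By (\ref{bounded}) and (\ref{slope}), $c(\Psi_r)$ takes the value $(k+1)A$ in every subinterval of $[1,\infty)$ longer than $(k+2)D/\delta$. As it is monotone, (\ref{exact}) holds with $r_k=2+(k+2)D/\delta$. Combining this with (\ref{close}) and (\ref{null}), we find
\begin{equation*}
|\zeta(\Phi_r)-A|\leq(3A+D)/k\qquad\text{for }r\geq r_k.
\end{equation*}
For fixed $r$ and $L$, in a model of a large enough compact set, $C(r\beta,r\gamma)$ is an $L$-extension of $C(r\,\mathrm{Re}\,\alpha,r\,\mathrm{Im}\,\alpha)$. Since $r_k$ is independent of the model, the last inequality passes to the limit (\ref{limit}), and (\ref{value}) follows.

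\step{Step 8: conclusion.}
We begin with an elementary observation. Consider disjoint subsurfaces of negative Euler characteristic, with non-separating boundary curves, whose complement is a union of annuli. Then they contain a pants system. Indeed, a piece of positive genus can be cut along a curve which does not separate it. If a planar piece has at least four boundary curves, and $u_1,u_2,u_3$ are the homology classes of three of them, then one of the sums $u_i+u_j$ with $i\neq j$ is non-zero. We cut along a curve enclosing those two, and repeat until only pairs of pants remain.

In particular $\Sigma_0$ has a pants system. The construction in Step 5, which works equally in genus two, gives an adapted form $\alpha_0$. The boundary curves span an isotropic subspace $\Lambda\subset H_1(\Sigma_0;\Z/2)$. Let $\pi:\Sigma\to\Sigma_0$ be the cover with deck group $\Gamma=H_1(\Sigma_0;\Z/2)/\Lambda$. It has genus at least five. Each pair of pants lifts homeomorphically, the lifts form a pants system, and $\alpha=\pi^*\alpha_0$ is adapted to it.

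The statement of the Theorem is unaffected by rescaling the area form, and hence, by Moser's theorem, by any change of it. So we may assume that its pullback to $\Sigma$ has area one and satisfies the hypothesis of Step 7. Choose $0<\lambda'<\lambda<1/n^2$ and set
\begin{equation*}
\nu(\phi_H^1)=\zeta_\lambda(H\circ\pi)-\zeta_{\lambda'}(H\circ\pi).
\end{equation*}
The group $\Ham(\Sigma_0)$ is simply connected \cite{Pol}, and constants cancel by (\ref{lip}). So $\nu$ is a well-defined homogeneous quasimorphism, and by (\ref{lip}) it is $2n$-Lipschitz for $d_H$. It is non-zero, because by (\ref{area}) and (\ref{value}) its value on the time-one map of $C(r\,\mathrm{Re}\,\alpha_0,r\,\mathrm{Im}\,\alpha_0)$ tends to $3n(\lambda-\lambda')$.

For the vanishing statements, we first check that if $l\subset\Sigma_0$ is an essential simple closed curve, then every component of $\pi^{-1}(l)$ is non-separating. If $l$ is non-separating, each component projects to a non-zero homology class. If $l$ separates, the homology of each side is a non-zero symplectic subspace of $H_1(\Sigma_0;\Z/2)$, so it has non-trivial image in $\Gamma$. Every vertex of the graph dual to $\pi^{-1}(l)$ then has valence at least two, and this graph contains a cycle. As $\Gamma$ is transitive on its edges, no edge separates it.

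Suppose now that $H$ is constant on each member of a collection of disjoint pairs of pants in $\Sigma_0$, with essential boundary curves and with complement a union of annuli. By the above, their preimage contains a pants system, and (\ref{py}) gives $\nu(\phi_H^1)=0$. This applies to a map supported in a disc, since it is generated by a Hamiltonian supported there and the pairs of pants can be chosen to avoid the disc.

Finally, let $H$ be a Morse function with distinct critical values. Pruning the trees from its Reeb graph leaves $-\chi(\Sigma_0)$ trivalent vertices, and thin neighbourhoods of the corresponding figure eights form such a collection of pairs of pants (see \cite{Py}). So $\nu$ vanishes on the time-one map of $\tau\circ H$ whenever $\tau:\R\to\R$ is locally constant near the critical values. These functions are uniformly dense in $C^\infty(\Sigma_0)$, and so by (\ref{lip}) $\nu$ vanishes on all autonomous maps.
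\end{proof}

\begin{remark}
The map $\phi$ in the Corollary can be taken to be the commutator of the time-$r$ flows of $\mathrm{Re}\,\alpha_0$ and $\mathrm{Im}\,\alpha_0$, for any large $r$. These are reparametrizations of the vertical and horizontal flows of a translation surface. They are autonomous and preserve area, but they are not Hamiltonian.
\end{remark}

\vspace{0.3cm}

The argument needs $2g-2>0$, so it says nothing about the sphere or the torus. It also leaves two questions open in higher genus. The limit (\ref{value}) is affine in $\lambda$, so our computation detects only one dimension in the space spanned by the differences $\zeta_\lambda-\zeta_{\lambda'}$, and we do not know whether that space is infinite dimensional. Nor do we know whether $\nu$ vanishes on all maps of zero topological entropy. If it does, the Corollary would extend to products of such maps, giving a Hofer-stable form of the unboundedness of the entropy norm proved in \cite{BM}.

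\vspace{0.3cm}

\end{document}
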